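\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\mulc}{\mu_{\mathrm{lc}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
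\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{exam}[prop]{Example}
\theoremstyle{remark}
\newtheorem*{thmA}{\bf{Theorem A}}
\newtheorem*{thmB}{\bf{Theorem B}}

\title[Projectivity of the moduli of Calabi-Yau cones]{Projectivity of the moduli of Calabi-Yau cones and relative D-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\setcounter{tocdepth}{1}

\begin{abstract}
Calabi-Yau cones with a fixed Reeb vector and Hilbert function form a proper algebraic space, by a theorem of Odaka.
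We show that this space is projective, also when the Reeb vector is irrational.
More generally, the weighted CM line bundle is ample on every proper moduli space of weighted solitons.
The proof applies uniform relative D-stability to the Harder-Narasimhan filtration of a family twisted by a torus.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y$ be a Fano cone, that is, a log terminal affine variety with a torus action and a Reeb vector $\xi$ contracting $Y$ to its vertex.
It carries a Ricci-flat K\"ahler cone metric with Reeb vector $\xi$ exactly when it is K-polystable.
This was proved in \cite{CS19} for isolated singularities, where the link is a Sasaki-Einstein manifold, and in \cite{Li21} in general.
We then call $Y$ a Calabi-Yau cone.
Odaka \cite{Oda24} constructed the moduli space of these cones as a proper algebraic space.
The aim of this paper is to show that it is projective.

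If $\xi$ is rational, $Y$ is an orbifold cone over a K\"ahler-Einstein log Fano pair.
Projectivity then essentially follows from the ampleness of the CM line bundle, due to \cite{CP21}, \cite{Pos22}, \cite{XZ20} and \cite{LXZ22}.
For irrational $\xi$ the question has, to our knowledge, remained open.
One can still divide $Y$ by a rational Reeb vector, but the quotient $(X,\D)$ is in general K-unstable.
What it carries is a {\em $g$-soliton} in the sense of \cite{BWN14}, a solution of
\begin{equation}\label{soliton}
g(m_\phi)(dd^c\phi)^n=e^{-\phi}.
\end{equation}
Here $\phi$ is a metric on $-(K_X+\D)$, $m_\phi$ is the moment map of a torus, and $g$ is a positive function on the moment polytope.
For a cone $g$ is a negative power of an affine function \cite{AC21}, \cite{Li21}.
Exponential and affine weights give K\"ahler-Ricci solitons and Mabuchi solitons.

\begin{thmA}
The moduli space of Calabi-Yau cones with a fixed Reeb vector and a fixed Hilbert function is a projective scheme.
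In particular its open subspace which parametrizes cones over smooth Sasaki-Einstein manifolds is quasi-projective.
\end{thmA}

We deduce this from a statement for arbitrary weights.
To a family of log Fano pairs with a torus action we attach an $\R$-line bundle $\Lambda_g$ on the base, which is a positive multiple of the CM line bundle when $g=1$.
A {\em stack of $g$-solitons} is, roughly, an algebraic stack of such pairs whose closed points admit $g$-solitons. See Definition \ref{stack}.

\begin{thmB}
Let $\cM$ be a stack of $g$-solitons with a good moduli space $M$.
Then $\Lambda_g$ descends to $M$, and it is ample on every closed subspace of $M$ which is proper over $\C$.
\end{thmB}

We do not construct moduli spaces here.
For cones this is done in \cite{Oda24}.
For K\"ahler-Ricci solitons an analytic moduli space was built in \cite{Ino19} and a proper algebraic one was proposed in \cite{BLXZ23}. Theorem B shows that any proper good moduli space of them is projective.
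It also applies directly to complete families, as in Example \ref{complete family}.

The main tool comes from Hisamoto's work on Mabuchi solitons \cite{His19}.
There the existence of the metric is characterized by the inequality $D_g^\NA\geq\sigma J_T^\NA$.
The left side is the modified D-energy of a test configuration, and the right side is its J-energy minimized over twists by a torus.
The inequality is carried to limits of test configurations by bounding the minimizing twists, a step which is due to \cite{Li22}.
Han and Li \cite{HL23} extended the characterization to all weights and to singular pairs.
We apply it to the Harder-Narasimhan filtration of a family over a curve.
The modified Monge-Amp\`ere energy of this filtration is $-\deg\Lambda_g$, and twisting the filtration amounts to twisting the family by a principal torus bundle.
Thus after a twist $\deg\Lambda_g$ controls the J-energy.

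The use of this filtration, of its log canonical slope and of twisted families is due to Xu and Zhuang \cite{XZ20}, who treated $g=1$ and built on \cite{CP21}.
Their proof of bigness works with intersection numbers on fiber products of the family.
For a general weight $\Lambda_g$ is not given by such an intersection number, and we proceed differently.
We show that the J-energy bounds the slopes, from both sides, of the vector bundles which encode the fibers and their boundaries (Theorem \ref{slope bound}).
A variant of Koll\'ar's ampleness lemma \cite{Kol90} then bounds the degree of each modular function on the curve by a fixed multiple of $\deg\Lambda_g$ (Proposition \ref{degree bound}).
Only one soliton fiber is used in these estimates, and the weight enters the constants only through its bounds and the stability constant of that fiber.

\section{Weighted solitons and D-stability of filtrations}

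\subsection{Notation}

We work over $\C$.
A log Fano pair $(X,\D)$ is a projective klt pair of dimension $n\geq1$, with an effective $\Q$-divisor $\D$, such that $L:=-(K_X+\D)$ is ample.
We fix $r$ such that $r\D$ is integral, $rL$ is Cartier and $\bigoplus_{k\in r\N}R_k$ is generated by $R_r$, where $R_k:=H^0(X,kL)$.
Limits in $k$ are taken along $k=r\cdot j!$.
We write $A(v)$ for the log discrepancy of a divisorial valuation $v$.

Let a torus $T$ act faithfully on $(X,\D)$.
The action lifts canonically to $L$, so that $R_k=\bigoplus_\chi R_{k,\chi}$.
The moment polytope $P$ is the closure of the set of $\chi/k$ with $R_{k,\chi}\neq0$.
We fix a smooth function $g\colon P\to\R_{>0}$ and put $\kappa:=\max g/\min g$.
A $g$-soliton is an invariant finite energy solution of (\ref{soliton}), as in \cite{HL23}.
We denote by $\Aut_T(X,\D)$ the identity component of the centralizer of $T$ in $\Aut(X,\D)$.

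\subsection{Energies of a filtration}

A filtration $\cF$ is a decreasing, left-continuous, multiplicative and linearly bounded family of $T$-invariant subspaces $\cF^\lambda R_k$, $\lambda\in\R$.
Let $\lambda_{k,\chi,i}$ be its jumping numbers on $R_{k,\chi}$. We set
\begin{equation}\label{energy}
E_g(\cF):=\lim_{k\to\infty}\frac{\sum_{\chi,i}g(\chi/k)\lambda_{k,\chi,i}}{k\sum_\chi g(\chi/k)\dim R_{k,\chi}},
\qquad
\lambda_{\max}(\cF):=\sup_{k,\chi,i}\frac{\lambda_{k,\chi,i}}{k},
\end{equation}
and $E:=E_1$, $J:=\lambda_{\max}-E$.
For a test configuration $E_g$ is the modified non-Archimedean Monge-Amp\`ere energy of \cite[Section 5]{HL23}.
Comparing the sums term by term gives
\begin{equation}\label{J vs J_g}
\kappa^{-1}J\leq\lambda_{\max}-E_g\leq\kappa J,
\end{equation}
and, whenever $\cF'\subset\cF$,
\begin{equation}\label{monotone}
0\leq E_g(\cF)-E_g(\cF')\leq\kappa\,(E(\cF)-E(\cF')).
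\end{equation}

Let $\cF_k\subset\cF$ be the filtration of $\bigoplus_mR_{mk}$ generated by the subspaces $\cF^\lambda R_k$ with $\lambda\in\Z$.
It defines an ample test configuration, and $E(\cF_k)\to E(\cF)$ by \cite{BC11}, \cite{Sze15}.
The termwise form of (\ref{monotone}) now shows that the limit in (\ref{energy}) exists for every $\cF$, and that $E_g(\cF_k)\to E_g(\cF)$.
Normalizing the test configuration does not change its Duistermaat-Heckman measure \cite{BHJ17}. By (\ref{monotone}) it does not change $E_g$ either.

For $t<\lambda_{\max}$ let $\fa_k^t$ be the base ideal of $\cF^{kt}R_k$, and put $v(\fa_\bullet^t):=\inf_kv(\fa_k^t)/k$.
This is a non-decreasing convex function of $t$. It vanishes for $t\leq t_0$, with $t_0$ independent of $v$.
We have
\begin{equation*}
\lct(\cF,t):=\lim_{k\to\infty}k\lct(X,\D;\fa_k^t)=\inf_v\frac{A(v)}{v(\fa_\bullet^t)},
\end{equation*}
where $v$ runs through divisorial valuations \cite[Section 1]{BJ20}.
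Following \cite{XZ20} we define the log canonical slope
\begin{equation*}
\mulc(\cF):=\sup\{t<\lambda_{\max}:\lct(\cF,t)>1\}.
\end{equation*}

\subsection{Uniform relative D-stability}

Let $T'$ be a maximal torus of $\Aut_T(X,\D)$. It contains $T$.
If $\cF$ is $T'$-invariant and $\eta\in\Hom(\G_m,T')\otimes\R$, the twist $\cF_\eta$ is obtained by adding $\langle\chi,\eta\rangle$ to the jumping numbers on the $T'$-weight space of each weight $\chi$.
We put
\begin{equation*}
J_{T'}(\cF):=\inf_\eta J(\cF_\eta).
\end{equation*}
The function $\eta\mapsto J(\cF_\eta)$ is Lipschitz, with a constant depending only on the polytope of $T'$.
The non-Archimedean L-functional of the test configuration $\cF_k$ is
\begin{equation*}
L^\NA(\cF_k)=\inf_v\,(A(v)+\phi_k(v)),\qquad
\phi_k(v):=\frac1k\max_{\lambda\in\Z}\big(\lambda-v(\cF^\lambda R_k)\big).
\end{equation*}
Here $v$ runs through all rational multiples $c\ord_F$, $c\geq 0$, of prime divisors over $X$ \cite{BHJ17}.

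\begin{thm}[\cite{HL23}, Theorem 1.7; \cite{His19} for Mabuchi solitons]\label{HL}
If $(X,\D)$ admits a $g$-soliton, there is $\sigma>0$ such that
$L^\NA-E_g\geq\sigma J_{T'}$
for all $T'$-equivariant ample test configurations.
\end{thm}

The difference $E_g(\cF_\eta)-E_g(\cF)$ is linear in $\eta$ and independent of $\cF$.
Since $L^\NA$ vanishes on the product configurations of $\pm\eta$, the theorem implies
\begin{equation}\label{Futaki}
E_g(\cF_\eta)=E_g(\cF).
\end{equation}
We need the inequality for filtrations which are not finitely generated.
The first half of the next proof is the comparison of $L^\NA$ and $\mulc$ in \cite{XZ20}. The second half is the control of twists in \cite{His19}, \cite{Li22}.

\begin{prop}\label{stability}
In the situation of Theorem \ref{HL}, every $T'$-invariant filtration satisfies
\begin{equation*}
\mulc(\cF)-E_g(\cF)\geq\sigma J_{T'}(\cF).
\end{equation*}
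\end{prop}

\begin{proof}
We first show $L^\NA(\cF_k)\leq\mulc(\cF)$.
The trivial valuation gives $L^\NA(\cF_k)\leq\lambda_{\max}$.
Take $t<t'<L^\NA(\cF_k)$. We may assume $t_0<t$.
For a divisorial $v$ put $\psi(s):=v(\fa_\bullet^s)$, and suppose that $\psi(t')>A(v)$.
Then $\psi$ has a supporting line at $t'$ of positive slope $1/c$, so
\begin{equation*}
\phi_k(cv)\leq\sup_{s<\lambda_{\max}}(s-c\psi(s))\leq t'-c\psi(t').
\end{equation*}
Hence $A(cv)+\phi_k(cv)<t'$. The same holds for a nearby rational $c$, which is a contradiction.
Thus $\psi(t')\leq A(v)$, and convexity gives $\psi(t)\leq\frac{t-t_0}{t'-t_0}A(v)$ for all $v$.
This means $\lct(\cF,t)>1$, as required.

The normalized jumping numbers of the $\cF_k$ are bounded independently of $k$, and the polytope of $T'$ has non-empty interior.
So $J((\cF_k)_\eta)\geq b\,|\eta|-B$ with $b,B>0$ independent of $k$, while $J(\cF_k)$ is bounded.
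The minimizers $\eta_k$ are therefore bounded, and we may assume $\eta_k\to\eta$.
For this fixed $\eta$ we have $\lambda_{\max}((\cF_k)_\eta)\to\lambda_{\max}(\cF_\eta)$ by superadditivity, and $E((\cF_k)_\eta)\to E(\cF_\eta)$.
The uniform Lipschitz bound gives $J((\cF_k)_{\eta_k})\to J(\cF_\eta)$.
It remains to let $k\to\infty$ in
$\mulc(\cF)-E_g(\cF_k)\geq\sigma J((\cF_k)_{\eta_k})$.
\end{proof}

\subsection{J-energy and log canonical threshold}

The next lemma does not use stability. Estimates of this kind also appear in \cite{XZ20}.

\begin{lem}\label{J controls lct}
For each $\delta>0$ there is $B_\delta>0$ such that every filtration satisfies
\begin{equation*}
\lct(\cF,t)>\delta\qquad\text{for all }\ t<\lambda_{\max}(\cF)-B_\delta J(\cF).
\end{equation*}
\end{lem}

\begin{proof}
For a prime divisor $F$ over $X$ let $\tau$ be the pseudoeffective threshold of $L$ along $F$.
The $\alpha$-invariant $\alpha=\inf_FA(F)/\tau$ is positive \cite{BJ20}.
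We also have
\begin{equation}\label{Fujita}
\vol(L-xF)\leq\big(1-(x/\tau)^n\big)\vol(L)\qquad(0\leq x\leq\tau).
\end{equation}
Indeed $\vol(L-xF)=n\int_x^\tau Q(y)dy$ for the restricted volume $Q$, and $Q(y)/y^{n-1}$ is non-increasing by the Brunn-Minkowski inequality. See the proof of \cite[Proposition 2.1]{Fuj19}.
Hence $\int_0^xQ\geq(x/\tau)^n\int_0^\tau Q$, which is (\ref{Fujita}).

Suppose $t<\lambda_{\max}$ and $\lct(\cF,t)\leq\delta$.
Then some $F$ satisfies
\begin{equation*}
x:=\ord_F(\fa_\bullet^t)\geq\frac{A(F)}{2\delta}\geq\frac{\alpha\tau}{2\delta}.
\end{equation*}
All sections in $\cF^{kt}R_k$ vanish along $F$ to order at least $kx$.
By (\ref{Fujita}), the proportion of jumping numbers below $kt$ is asymptotically at least $(\alpha/2\delta)^n$.
So $J(\cF)\geq(\alpha/2\delta)^n(\lambda_{\max}-t)$, and we may take $B_\delta=(2\delta/\alpha)^n$.
\end{proof}

\section{Families over a curve}

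A {\em Fano family} over a smooth variety $S$ is a flat projective morphism $f\colon\cX\to S$ with an effective $\Q$-divisor $\D$ containing no fiber, such that $L:=-(K_{\cX/S}+\D)$ is $\Q$-Cartier and all fibers are log Fano pairs.
We assume that $r\D$ is integral, that $rL$ is Cartier, and that $T$ acts fiberwise.
By the Kawamata-Viehweg theorem, $\cR_k:=f_*\cO(kL)=\bigoplus_\chi\cR_{k,\chi}$ is locally free and commutes with base change.

In this section the base is a smooth projective curve $C$.
We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder-Narasimhan slopes of a vector bundle. Both are additive for tensor products.

\subsection{Semipositivity}

We use the following form of weak positivity \cite[Theorem D]{DM19} (see also \cite{PT18}).
Let $p\colon\tilde\cX\to C$ be a fibration of a smooth projective variety, and let $\tilde\Gamma$ be a simple normal crossing $\Q$-divisor with coefficients in $[0,1)$.
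If $\tilde N$ is an integral divisor with $\tilde N\sim_\Q m(K_{\tilde\cX/C}+\tilde\Gamma)$ for an integer $m\geq1$, then $p_*\cO(\tilde N)$ is nef.

\begin{lem}\label{semipositivity}
Let $0\leq\Gamma\leq\Gamma^+$ be $\Q$-divisors on $\cX$.
Assume that $K_\cX+\Gamma^+$ is $\Q$-Cartier and that $(\cX,\Gamma^+)$ is klt over a dense open subset of $C$.
If $N$ is an integral Weil divisor with $N\sim_\Q m(K_{\cX/C}+\Gamma)$ for an integer $m\geq1$, then $f_*\cO(N)$ is nef.
\end{lem}

\begin{proof}
Write $N=m(K_{\cX/C}+\Gamma)+\frac1q\dv w$.
Take a log resolution $\pi\colon\tilde\cX\to\cX$ of $(\cX,\Gamma^+)$ and put $p=f\circ\pi$,
\begin{equation*}
\tilde N:=m(K_{\tilde\cX/C}+\tilde\Gamma)+\tfrac1q\dv_{\tilde\cX}w.
\end{equation*}
Here $\tilde\Gamma$ is the strict transform of the fractional part of $\Gamma$, plus each exceptional divisor $F$ with the coefficient $\gamma_F\in[1-\frac1m,1)$ which makes $\tilde N$ integral.
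Then $p_*\cO(\tilde N)$ is a nef subsheaf of $f_*\cO(N)$. It suffices to show that the two agree generically.

Over a small open subset of $C$ the pair is klt and $\Gamma$ equals its fractional part.
Let $s$ be a rational function with $\dv s+N\geq0$ over this subset.
The divisor $\dv s+N+m(\Gamma^+-\Gamma)$ is effective and $\Q$-Cartier.
Write $\pi^*(K_\cX+\Gamma^+)=K_{\tilde\cX}+\sum\gamma_F^+F$, so that $\gamma_F^+<1$.
Pulling back, we see that the coefficient of $\dv s+\tilde N$ along an exceptional $F$ is at least $m(\gamma_F-\gamma_F^+)>-1$.
Being an integer, it is non-negative.
\end{proof}

\subsection{Harder-Narasimhan filtration}

Let $\cF^\lambda\cR_k$ be the largest subbundle of $\cR_k$ with $\mu_{\min}\geq\lambda$.
These subbundles are multiplicative, linearly bounded, and invariant under fiberwise automorphisms of the family \cite{XZ20}.
Fix $c\in C$ and restrict them to the fiber $(X,\D)$ over $c$.
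We obtain a filtration $\cF$ whose jumping numbers on $R_{k,\chi}$ are the slopes of $\cR_{k,\chi}$. In particular
\begin{equation}\label{slopes}
\sum_i\lambda_{k,\chi,i}=\deg\cR_{k,\chi},\qquad\mu_{\max}(\cR_k)\leq k\lambda_{\max}(\cF).
\end{equation}
To keep track of the boundary we also use
\begin{equation*}
\cI_e:=f_*\cO(erL-r\D)\subset\cR_{er}.
\end{equation*}

\begin{prop}\label{lower slope}
Let $e\geq0$ be an integer. If $\lct(\cF,t)>e+1$, then
\begin{equation*}
\mu_{\min}(\cR_{er})\geq r(e+1)t-2,\qquad\mu_{\min}(\cI_e)\geq r(e+1)t-2.
\end{equation*}
In particular $\mulc(\cF)\leq2$.
\end{prop}

\begin{proof}
Let $\gamma$ be the genus of $C$, and let $\cX'$ be the fiber over a point $c'\neq c$.
For large $k$, a general member $G$ of the linear system $\cF^{kt}R_k$ makes $(X,\D+\frac{e+1}kG)$ klt.
The bundle $\cF^{kt}\cR_k\otimes\cO((2\gamma-\lfloor kt\rfloor)c')$ has $\mu_{\min}\geq2\gamma$, so it is globally generated.
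Hence $\frac1kG$ is the restriction of an effective $\Q$-divisor
\begin{equation*}
D\sim_\Q L-t_k\cX',\qquad t_k:=(\lfloor kt\rfloor-2\gamma)/k.
\end{equation*}
Put $j:=\lfloor r(e+1)t_k\rfloor$ and
\begin{equation*}
\Gamma^+:=\D+(e+1)D+\big((e+1)t_k-j/r\big)\cX'.
\end{equation*}
By inversion of adjunction $(\cX,\Gamma^+)$ is klt over a neighborhood of $c$.
Moreover $r(K_{\cX/C}+\Gamma^+)\sim_\Q erL-j\cX'$.
Lemma \ref{semipositivity}, with $m=r$ and $\Gamma=\Gamma^+$ or $\Gamma^+-\D$, shows that both bundles have $\mu_{\min}\geq j$.
As $t_k\to t$, we have $j\geq r(e+1)t-2$ for large $k$.
The last assertion is the case $e=0$, where $\cR_0=\cO_C$.
\end{proof}

\subsection{Twisted families}

Suppose that a torus $T'$ acts fiberwise on the family and commutes with $T$.
For $\eta\in\Hom(\G_m,T')$ we can twist the family by the principal $T'$-bundle obtained from $\cO(c')$ through $\eta$.
The new family is Zariski locally on $C$ isomorphic to the old one, and equal to it away from $c'$.
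With a suitable choice of sign, the $T'$-weight $\chi$ summand of $\cR_k$ is tensored by $\cO(\langle\chi,\eta\rangle c')$.
So the new Harder-Narasimhan filtration is $\cF_\eta$.

\begin{thm}\label{slope bound}
Fix a pair $(X,\D)$ with a $g$-soliton, a homomorphism from a torus $T'$ onto a maximal torus of $\Aut_T(X,\D)$, and integers $r,e\geq1$.
Then there is $B>0$ with the following property.
Consider any Fano family over a smooth projective curve, with commuting actions of $T$ and $T'$, whose fiber over some point $c$ is equivariantly isomorphic to $(X,\D)$.
Put $h:=-E_g(\cF)$.
Then $h\geq-2$, and after a twist of the family
\begin{equation*}
\mu_{\max}(\cR_r),\ \mu_{\max}(\cR_{er})\leq B(h+3),\qquad
\mu_{\min}(\cR_r),\ \mu_{\min}(\cI_e)\geq-B(h+3).
\end{equation*}
\end{thm}

\begin{proof}
Propositions \ref{stability} and \ref{lower slope} give $0\leq\sigma J_{T'}(\cF)\leq h+2$.
Every real $\eta$ is within a fixed distance from the image of $\Hom(\G_m,T')$.
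By the Lipschitz bound, some integral $\eta$ satisfies $J(\cF_\eta)\leq B_1(h+3)$, with $B_1$ depending only on the fixed data.
We twist by this $\eta$. By (\ref{Futaki}) this does not change $h$.
Now (\ref{J vs J_g}) gives
\begin{equation*}
-h\leq\lambda_{\max}(\cF)\leq2+\kappa B_1(h+3),
\end{equation*}
and the upper bounds follow from (\ref{slopes}).
Put $t:=-h-1-B_{e+1}J(\cF)$.
Lemma \ref{J controls lct} shows $\lct(\cF,t)>e+1\geq2$.
Applying Proposition \ref{lower slope} with the integers $1$ and $e$ we obtain the lower bounds.
\end{proof}

The constant $B$ is independent of the curve, and in particular of its genus.
The additive error will be removed by passing to finite covers.

\section{Modified CM line bundle}

\subsection{Stacks of solitons}

\begin{dfn}\label{stack}
Let $\cM$ be a connected algebraic stack of finite type with affine diagonal.
Let $f\colon\cX\to\cM$ be a flat projective morphism with a fiberwise faithful $T$-action and a linearized relatively ample line bundle $\cL$.
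We call $\cM$ a stack of $g$-solitons if the following hold for some $r$.
\begin{itemize}
\item[(M1)] For every smooth variety $S\to\cM$, the family $\cX_S$ is given a boundary $\D_S$ which makes it a Fano family, and an equivariant isomorphism $\cL_S\simeq\cO(-r(K_{\cX_S/S}+\D_S))$. These are compatible with base change and with isomorphisms in $\cM(S)$.
\item[(M2)] For every closed point $x$, the fiber $(X_x,\D_x)$ admits a $g$-soliton, and $\Aut^0(x)\to\Aut_T(X_x,\D_x)$ is surjective.
\item[(M3)] Each isomorphism class of pairs occurs at no more than countably many closed points.
\end{itemize}
\end{dfn}

Since $\cM$ is connected, all fibers have the same polytope.
Replacing $r$ by a multiple, we may assume that the locally free sheaves $\cR_k:=f_*\cL^{k/r}$ form an algebra generated by $\cR_r$.

\begin{exam}\label{complete family}
Let $M$ be a connected proper algebraic space carrying a family of Fano manifolds with a $T$-action, in which each isomorphism class occurs finitely many times.
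Suppose that every fiber admits a $g$-soliton and has $\Aut_T=T$.
Then $M\times BT$ is a stack of $g$-solitons, and Theorem B shows that $M$ is projective.
\end{exam}

From now on $\cM$ has a good moduli space $M$.
Recall from \cite{Alp13} that $\cM\to M$ is universally closed.
Each of its fibers contains a unique closed point. The stabilizer of this point is reductive, and has larger dimension than the other stabilizers in the fiber.

\subsection{Construction and descent}

Consider the classes
\begin{equation*}
\Lambda_{g,k}:=-\frac{\sum_\chi g(\chi/k)\det\cR_{k,\chi}}{k\sum_\chi g(\chi/k)\rk\cR_{k,\chi}}\in\Pic(\cM)\otimes\R.
\end{equation*}

\begin{prop}\label{descent}
There is $\Lambda_g\in\Pic(M)\otimes\R$ such that
\begin{equation*}
\deg_C\Lambda_g=\lim_{k\to\infty}\deg_C\Lambda_{g,k}=-E_g(\cF)
\end{equation*}
for every smooth projective curve $C\to\cM$, where $\cF$ is the Harder-Narasimhan filtration.
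\end{prop}

\begin{proof}
Let $\ell=\rk\cR_r$.
For $j>\ell$, the Koszul complex of $f^*\cR_r\to\cL$, tensored by $\cL^j$, has $f$-acyclic terms.
It pushes forward to an exact $T$-equivariant complex with terms $\bigwedge^i\cR_r\otimes\cR_{(j-i)r}$.
Take weight spaces and determinants.
By induction on $j$, all $\det\cR_{k,\chi}$ lie in the span $\Pi\subset\Pic(\cM)\otimes\Q$ of the finitely many with $k\leq\ell r$.

On $\Pi$ we have two kinds of rational linear forms: the degree on a curve $C\to\cM$, and the weight of a one-parameter subgroup of the stabilizer of a closed point.
Each of them converges along $\Lambda_{g,k}$.
For a curve the limit is $-E_g(\cF)$ by (\ref{slopes}).
For a one-parameter subgroup it is zero by (M2) and (\ref{Futaki}).
As $\Pi$ is finite dimensional, some $\Lambda_g\in\Pi\otimes\R$ takes all these limit values.

The vanishing of the weights is a system of rational linear equations.
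So $\Lambda_g$ is a real combination of line bundles all of whose weights vanish.
The identity components of the stabilizers of closed points act trivially on such a bundle.
The number of components is bounded because the inertia stack is of finite type.
Hence a power of the bundle descends to $M$, by \cite[Theorem 10.3]{Alp13}.
\end{proof}

Every complete curve in $M$ has a finite cover which lifts to $\cM$, by the next lemma. So the proposition determines the numerical class of $\Lambda_g$.

\subsection{Equivariant extension}

In order to twist a family we need the torus to act over the whole curve.

\begin{lem}\label{extension}
Let $C^\circ$ be a dense open subset of a smooth projective curve $C$.
Let $x\colon C^\circ\to\cM$ be given with a homomorphism $T'\times C^\circ\to\Aut(x)$ from a torus, and assume that $C^\circ\to M$ extends to $C$.
After a finite cover of $C$, both $x$ and the action extend over $C$, lifting the map to $M$.
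\end{lem}

\begin{proof}
Let $K$ be the function field and $\cO\subset K$ the local ring of a missing point.
We first extend over $\cO$, allowing finite extensions of $K$ and of the valuation.
By \cite[Theorem 4.12]{AHR20}, \'etale locally on $M$ we have $\cM=[V/G]$ and $M=V/\!/G$, with $V$ affine and $G$ reductive.
So $x$ is given by $y\in V(K)$ and a homomorphism $\rho\colon T'_K\to G_K$ fixing $y$.
All maximal tori of $G_{\bar K}$ are conjugate, so we may assume that $\rho$ is defined over $\C$.

Let $V^\rho$ be the fixed locus and $G^\rho$ the centralizer.
The latter has finite index in the normalizer of $\rho(T')$, so $V^\rho/\!/G^\rho\to V/\!/G$ is finite by Luna's theorem \cite{Lun75}.
Thus the image of $y$ in $V^\rho/\!/G^\rho$ is defined over $\cO$.
Semistable reduction \cite[Theorem A.8]{AHH23} extends $y$ to an $\cO$-point of $[V^\rho/G^\rho]$.
This is an equivariant extension of $x$.

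Now take a Galois extension of the original $K$ containing the fields used at all missing points.
The Galois group permutes transitively the points over a given one, and $x$ is defined over $K$.
So we have an equivariant extension at each of them.
These spread out to Zariski neighborhoods and glue with $x$.
\end{proof}

\section{Positivity and proof of the main theorems}

\subsection{Modular functions}\label{modular}

Let $Z\subset M$ be an integral closed subspace of dimension $d\geq1$, proper over $\C$.

\begin{lem}\label{generic family}
There are a smooth variety $S\to\cM$, a torus $T'$ and a homomorphism $T'\times S\to\Aut$ to the stabilizer group scheme, with the following properties.
The map $S\to M$ is quasi-finite with dense image in $Z$.
Every $s\in S(\C)$ maps to a closed point of $\cM$, and $T'$ is a maximal torus of its stabilizer.
\end{lem}

\begin{proof}
Let $\cM_j$ be the closed substack of points over $Z$ with stabilizer of dimension at least $j$.
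Its image in $Z$ is closed.
Take the largest $j$ for which the image is $Z$.
Away from the image of $\cM_{j+1}$, the $\C$-points of $\cM_j$ are closed.
In an atlas of this part of $\cM_j$ choose a smooth locally closed subvariety $S$, quasi-finite and dominant over $Z$.
Shrink $S$ and pass to a finite \'etale cover.
Then the stabilizer group scheme is smooth, and a maximal torus of its geometric generic fiber spreads out to a split subtorus.
It is maximal in every fiber because the reductive rank is lower semicontinuous \cite[XII, 1.7]{SGA3}.
\end{proof}

Each fiber $X_s$ is embedded by $|rL|$.
Consider the subspaces
\begin{equation*}
\cK_s\subset\cK'_s\subset S^eH^0(X_s,rL)
\end{equation*}
of forms which vanish on $X_s$, and of forms whose restriction to $X_s$ vanishes along $r\D_s$.
Take $e$ large and shrink $S$.
Then $X_s$ is the zero locus of $\cK_s$, the divisor $r\D_s$ is the fixed part of $\cK'_s$, and these spaces form subbundles of $S^e\cR_r$, of ranks $a$ and $a'$.

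Let $G=\GL_\ell$, and let $\mathrm{Fr}\to S$ be the frame bundle of $\cR_r$.
Pl\"ucker coordinates give an equivariant morphism
\begin{equation*}
\Phi\colon\mathrm{Fr}\to\P(U),\qquad U:=\textstyle\bigwedge^aS^e\C^\ell\otimes\bigwedge^{a'}S^e\C^\ell,
\end{equation*}
to the space of lines in $U$.
Let $Q$ be the closure of the image.
A point $y$ of the image determines an embedded pair.
By (M3) the constructible image of $\Phi^{-1}(y)$ in $S$ is countable, hence finite.
Over each of its points $\Phi^{-1}(y)$ is a coset of the stabilizer $G_y$.
It follows that a general orbit has codimension $d$ in $Q$.
By Rosenlicht's theorem there are algebraically independent invariant rational functions $u_1,\dots,u_d$ on $Q$.
They descend to algebraically independent rational functions on $S$.

Let $\C[Q]_m$ be the part of degree $m$ of the homogeneous coordinate ring.
For large $m$ the $G$-modules
\begin{equation*}
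W_i:=\{w\in\C[Q]_m:u_iw\in\C[Q]_m\}
\end{equation*}
are non-zero.
Their base loci are invariant, so after shrinking $S$ the image of $\Phi$ avoids them.
Shrinking once more, we choose a smooth projective compactification $\bar S$ on which $S\to Z$ and all $u_i\colon S\to\P^1$ extend to morphisms.
Then
\begin{equation*}
H:=\sum_iu_i^*\cO_{\P^1}(1)
\end{equation*}
is nef and $H^d>0$.
We denote the pull-back of $\Lambda_g$ to $\bar S$ by the same letter, and we fix a point $s_0\in S$.

\subsection{Degree estimate}

\begin{prop}\label{degree bound}
There is $\e>0$ such that $\Lambda_g\cdot C\geq\e H\cdot C$ for every irreducible curve $C\subset\bar S$ through $s_0$.
\end{prop}

\begin{proof}
The inequality is unchanged by normalization and finite covers.
By Lemma \ref{extension} we may assume that $C$ is smooth and that the family over the preimage of $S$ extends $T'$-equivariantly to $C\to\cM$.
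Proposition \ref{descent} gives $h=\Lambda_g\cdot C$.
By (M2), Theorem \ref{slope bound} applies with the fixed fiber over $s_0$. We perform the twist it provides.
In the sequel $B$ denotes various constants independent of $C$.

Let $\cK$ be the kernel of the surjection $S^e\cR_r\to\cR_{er}$ on $C$, and let $\cK'$ be the preimage of $\cI_e$.
Their general fibers are the spaces $\cK_s$ and $\cK'_s$ above.
The slope bounds give
\begin{align*}
\deg\cK&=\deg S^e\cR_r-\deg\cR_{er}\geq-B(h+3),\\
\deg\cK'&=\deg\cK+\deg\cI_e\geq-B(h+3).
\end{align*}
So $\cN:=\det\cK\otimes\det\cK'$ has degree at least $-B(h+3)$.

For a $G$-module $W$ let $W(\cR_r)$ be the associated bundle on $C$.
The natural map $\cN\to U(\cR_r)$ takes values in the cone over $Q$, since this holds generically.
For a point $y$ of that cone, $w\mapsto w(y)$ and $w\mapsto(u_iw)(y)$ are two elements of $W_i^*$.
They depend on $y$ equivariantly, and as homogeneous polynomials of degree $m$.
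We obtain regular homomorphisms
\begin{equation*}
\theta,\theta'\colon\cN^m\to W_i^*(\cR_r),\qquad\theta'=u_i\theta.
\end{equation*}
The map $\theta$ is non-zero because $\Phi$ avoids the base locus of $W_i$.
As $\theta'$ is regular, $\theta$ vanishes along the polar divisor of $u_i|_C$. Therefore
\begin{equation*}
m\deg\cN+\deg(u_i|_C)\leq\mu_{\max}(W_i^*(\cR_r)).
\end{equation*}
By complete reducibility $W_i^*$ is a direct summand of $S^mU$, and hence of $(\C^\ell)^{\otimes me(a+a')}$.
So the right side is at most $me(a+a')\mu_{\max}(\cR_r)\leq B(h+3)$.
Summing over $i$ we get
\begin{equation*}
H\cdot C\leq B(\Lambda_g\cdot C+3).
\end{equation*}
The same holds, with the same $B$, on a cover of $C$ of any degree $q$.
Dividing by $q$ and letting $q\to\infty$, we obtain the claim with $\e=1/B$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Descent is Proposition \ref{descent}.
Let $Z$ be as in subsection \ref{modular}.
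If $d=1$, Proposition \ref{degree bound} for $C=\bar S$ gives $\Lambda_g\cdot Z>0$.
Hence $\Lambda_g$ is nef on every proper closed subspace of $M$.

Let $d\geq2$, and let $N_1,\dots,N_{d-1}$ be ample divisors on $\bar S$.
General members through $s_0$ of large multiples of the $N_i$ meet in a smooth connected curve. So
\begin{equation*}
(\Lambda_g-\e H)\cdot N_1\cdots N_{d-1}\geq0.
\end{equation*}
By continuity this holds for nef real classes $N_i$.
Taking each $N_i$ to be $\Lambda_g$ or $H$, we find
\begin{equation*}
\Lambda_g^d\geq\e\Lambda_g^{d-1}\cdot H\geq\dots\geq\e^dH^d>0.
\end{equation*}
Thus $\Lambda_g^d\cdot Z>0$ for every $Z$.
An $\R$-line bundle with this property on a proper algebraic space is a positive combination of ample line bundles, by the Nakai-Moishezon criterion of \cite{FM23}.
\end{proof}

\subsection{Fano cones}

Let $\hat T$ be the torus generated by the Reeb vector $\xi$.
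A Fano cone $Y=\Spec\bigoplus_\chi A_\chi$ has $A_0=\C$, and $\langle\chi,\xi\rangle>0$ for all other weights. Its Hilbert function is $\chi\mapsto\dim A_\chi$.
We write $\dim Y=n+1$ and assume $n\geq1$, as the only one-dimensional cone is $\C$.
A family of cones is a flat affine family with a fiberwise $\hat T$-action which is $\Q$-Gorenstein in the sense of Koll\'ar. That is, the reflexive powers $\omega^{[k]}$ of the relative canonical sheaf commute with base change.

\begin{thm}[\cite{Oda24}, using \cite{LWX21}, \cite{XZ24}]\label{Odaka}
Families of K-semistable Fano cones with fixed $\hat T$, $\xi$ and Hilbert function form an algebraic stack of finite type.
It has a proper good moduli space, and its closed points are the K-polystable cones.
\end{thm}

Let $\cM$ be a connected component of this stack.
Its diagonal is affine, since an equivariant isomorphism is determined by its effect on finitely many $A_\chi$.
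Choose a primitive one-parameter subgroup $\zeta$ in the Reeb cone, and put $T:=\hat T/\zeta(\G_m)$.

For one cone $Y$, the complement of the vertex is a Seifert $\G_m$-bundle over $X:=\Proj A$, where $A$ is graded by $\zeta$.
Its branch divisor is $\D=\sum(1-1/m_i)D_i$, where $m_i$ is the order of the stabilizer over $D_i$.
The pair $(X,\D)$ is log Fano, and $K_X+\D$ pulls back equivariantly to $K_Y$ \cite{Kol04}.
Let $r\chi_0$ be the weight of a homogeneous generator of $\omega_Y^{[r]}$. The rational character $\chi_0$ is constant on $\cM$.
The weights of $R_k$ are the $\chi-k\chi_0$ such that $A_\chi\neq0$ and $\langle\chi-k\chi_0,\zeta\rangle=0$.
Hence
\begin{equation*}
g(x):=\langle x+\chi_0,\xi\rangle^{-n-2}
\end{equation*}
is smooth and positive on $P$.

\begin{thm}[\cite{Li21}, Section 2]\label{Li}
If the Fano cone $Y$ is K-polystable, then $(X,\D)$ admits a $g$-soliton.
\end{thm}

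\begin{proof}[Proof of Theorem A]
We check that $\cM$ is a stack of $g$-solitons.

(M1) The relative $\Proj$ of the universal cone is flat and projective over $\cM$.
The indices of the cones and the orders of the stabilizers in $\zeta(\G_m)$ are bounded, because $\cM$ is of finite type.
So for sufficiently divisible $r$ the sheaf $\omega^{[-r]}$ is invertible, and descends to a $T$-linearized relatively ample line bundle $\cL$.
Over a smooth base the total space is again a Seifert bundle away from the vertices. Its branch divisor $\D_S$ gives the isomorphism in (M1).
To see that $\D_S$ commutes with base change, note that the family of cones is smooth at the codimension one points of its fibers.
There the fixed locus of each finite subgroup of $\zeta(\G_m)$ is smooth over the base and commutes with base change.

(M2) The soliton exists by Theorem \ref{Li}.
Write $A=\bigoplus_jH^0(X,\lfloor jD\rfloor)$ for a $\Q$-divisor $D$ whose fractional part has the denominators $m_i$ along the $D_i$ \cite{Kol04}.
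The connected linear group $\Aut_T(X,\D)$ preserves each $D_i$ and acts trivially on $\Cl(X)$.
So each of its elements moves $D$ by a principal divisor, and lifts to a graded automorphism of $A$.
The lifts form an extension by $\G_m$.
This connected group normalizes $\hat T$ and therefore centralizes it, which proves the surjectivity.

(M3) The group $\Cl(X)$ of a log Fano pair is finitely generated.
So $(X,\D)$ determines $D$, up to principal divisors, within a countable set, and likewise the graded ring $A$.
For a given $A$, the homomorphisms from $\hat T$ to the linear algebraic group of graded automorphisms form countably many conjugacy classes.

Theorems \ref{Odaka} and B now show that $\Lambda_g$ is ample on $M$. Hence $M$ is a projective scheme.

Finally, the cones which are singular away from the vertex form a closed substack, since $\cX\to\cM$ is proper.
Its image in $M$ is closed. It consists of the points whose polystable representative is singular away from the vertex, because a closed substack contains the closed point of each fiber that it meets.
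The complement is open, and by \cite{CS19} it parametrizes the cones over smooth Sasaki-Einstein manifolds.
\end{proof}

\end{document}
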